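\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\Z{\mathbf{Z}}\def\Q{\mathbf{Q}}\def\R{\mathbf{R}}\def\C{\mathbf{C}}
\def\F{\mathbf{F}}\def\A{\mathbf{A}}\def\T{\mathbf{T}}\def\Y{\mathbf{Y}}
\def\N{\mathrm{N}}\def\cO{\mathcal{O}}\def\cE{\mathcal{E}}
\def\fp{\mathfrak{p}}\def\fq{\mathfrak{q}}\def\ff{\mathfrak{f}}
\def\fP{\mathfrak{P}}\def\fb{\mathfrak{b}}\def\fs{\mathfrak{s}}\def\fr{\mathfrak{r}}
\def\Qbar{\overline{\Q}}\def\rhobar{\overline{\rho}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Explicit class field theory in polynomial time]{Shimura Curves and Explicit Class Field Theory in Polynomial Time}
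\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a quadratic extension, of any signature, of a totally real field. We prove that the ray class field of $K$ of conductor $\ff$ can be constructed by a deterministic algorithm in time polynomial in $\N\ff$. The result is unconditional, and it covers fields to which neither complex multiplication nor the rank one Stark conjecture applies. We also construct the ray class fields of any totally complex quartic field in polynomial time, up to an extension of exponent $2$.

The generators come from Brumer--Stark units and from Taylor coefficients of holomorphic differentials on cyclic covers of Shimura curves. We bound the heights of these coefficients and approximate them by linear algebra. The covers determine a modular Galois representation only up to a scalar. We find this scalar by comparison with a second representation, whose splitting field is given by the explicit class field theory of totally real fields.
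\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Explicit class field theory asks for a construction of the abelian extensions of a number field $K$. Dasgupta and Kakde gave one for totally real $K$ by proving a $p$-adic formula for Brumer--Stark units \cite{dk2}. Those units lie in CM fields, so they cannot by themselves generate the class fields of a field that is neither totally real nor CM.

In this paper we treat all quadratic extensions of totally real fields. We also prove that the construction is efficient. Any single class field can be found by a finite search, and a polynomial bound on the running time is a precise way to distinguish a construction from a search.

\subsection{Computing ray class fields}

For a nonzero ideal $\ff\subset\cO_K$, let $\Cl_\ff(K)$ be the narrow ray class group and $K(\ff)$ the narrow ray class field. Our main result is the following.

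\begin{theorem}\label{t:main}
Let $K$ be a quadratic extension of a totally real number field. There are a constant $C$ and a deterministic algorithm that, given $\ff$, computes a defining polynomial for $K(\ff)$ and the Artin isomorphism $\Cl_\ff(K)\cong\Gal(K(\ff)/K)$ in at most $C(\N\ff)^C$ bit operations.
\end{theorem}

A power of $\N\ff$ is unavoidable, since $K(f\cO_K)$ contains the $f$th roots of unity. An example is $K=\Q(\sqrt{2\cos(2\pi/7)})$. It has real places, so it contains no CM field. It also has two complex places, so the $L$-functions of its nontrivial ray class characters vanish to order at least $2$ at $s=0$, and their first derivatives produce no units.

The theorem has a consequence for a larger class of fields.

\begin{theorem}\label{t:quartic}
Let $K$ be a number field. Suppose that the complex conjugations in the Galois group of its Galois closure commute, and that they generate a group of order $2^r$ with $r\ge1$. Then the subfield of $K(\ff)$ fixed by the $2^{r-1}$-torsion of $\Cl_\ff(K)$ can be computed in deterministic time polynomial in $\N\ff$.

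In particular, if $K$ is any totally complex quartic field, one can compute in this time the subfield fixed by the $2$-torsion, and hence every abelian extension of odd degree and conductor dividing $\ff$.
\end{theorem}

For instance, this applies to the $S_4$-field defined by $X^4+X+1$.

\subsection{Fields of moduli of covers}\label{s:introcover}

The analytic part of the construction is a general statement about covers of a fixed curve. All number fields are viewed inside $\Qbar\subset\C$. Fix a smooth, projective, geometrically connected curve $X$ over a number field $k$, and a point $x\in X(k)$. Assume that $X$ has genus at least $3$ and is not hyperelliptic.

A \emph{marked cover} of degree $n$ is a triple $\Y=(Y,y_1,y_2)$, where $Y\to X_\C$ is a connected \'etale cover of degree $n$ and $y_1,y_2$ are points above $x$. It is specified by a transitive action of $\pi_1(X(\C),x)$ on $n$ letters together with two of the letters. Marked covers descend to $\Qbar$, and $G_k=\Gal(\Qbar/k)$ permutes their isomorphism classes. The \emph{field of moduli} $k(\Y)$ is the fixed field of the stabilizer of $\Y$.

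\begin{theorem}\label{t:cover}
There is a deterministic algorithm that, given a marked cover $\Y$ of degree $n$ and an integer $D\ge[k(\Y):\Q]$, computes in time polynomial in $nD$ a number field $k'$ with
\[ k(\Y)\subset k'\subset k(\Y)\cdot\overline{k(\Y)}. \]
Here the bar denotes complex conjugation.
\end{theorem}

\subsection{Explicit class field theory}

The general method for computing class fields is Kummer theory \cite{cs,fieker}. For a cyclic extension of prime degree $\ell$ it uses the class group and units of $K(\mu_\ell)$, and no classical algorithm is known that finds these in time polynomial in $\ell$. The analytic methods apply to special ground fields. Complex multiplication treats imaginary quadratic fields and part of the theory for CM fields; see \cite[\S1.4]{dk2} and \cite{asuncion}. For totally real fields there are Roblot's method \cite{roblot}, which rests on Stark's conjecture, the theorem of Dasgupta and Kakde, and its recent variant by Roset and Xu \cite{rx}. Radchenko and Wheeler have proved the algebraicity of Stark's invariants for real quadratic fields \cite{rw}. We know of no earlier polynomial bound for any $K$ that is neither totally real nor CM.

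Two ideas used below have clear precedents. Shimura found class fields of real quadratic fields in the torsion of modular Jacobians \cite{shimura}, and we use the same phenomenon on Shimura curves. The strategy of computing such torsion from a height bound and a numerical approximation is due to Couveignes and Edixhoven \cite{ec}, and was extended by Bruin \cite{bruin}. Closest to Theorem~\ref{t:cover} are the polynomial height bounds of Javanpeykar \cite{jav} and the power series method of Klug, Musty, Schiavone, Sijsling and Voight \cite{kmssv}.

Our results fall short of a solution of Hilbert's twelfth problem for all number fields. They say nothing about complex cubic fields, for example, and they prove no case of Stark's conjecture. The field $K$ is fixed throughout, and a finite amount of data depending on $K$ is built into the algorithm. We have made no attempt to obtain a practical exponent.

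\subsection{Summary of proof}

Let $F$ be totally real, let $K/F$ be quadratic, and let $\chi$ be a ray class character of $K$. After multiplying $\chi$ by a character from a fixed finite set, we obtain a character $\psi$ for which $\Ind\psi$ comes from a Hilbert modular form of weight one. For a suitable prime $\ell$, the reduction of $\Ind\psi$ occurs in $H^1(X(m),\F_\ell)$. Here $X(m)$ belongs to a tower of Shimura curves that depends only on $K$, and $m$ and $\ell$ are of polynomial size. Hecke operators give a cohomology class in this representation. The class defines a marked cover of a fixed curve, with a Galois orbit of polynomial size.

We compute the field of moduli of this cover by Theorem~\ref{t:cover}. To prove that theorem, we attach to $\Y$ the space $V$ of jets of holomorphic differentials at $y_1$ and $y_2$. Its field of definition is $k(\Y)$. Its height is controlled by Bost's lower bound for the Faltings height and by the radius of a $p$-adic disc over which the cover splits. The orthogonal projector onto $V$ is approximated to exponential precision by solving a linear system of polynomial size.

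One difficulty remains. Galois conjugation moves the base point of $X(m)$, and the field of moduli does not record this motion. Two further covers force the motion to lie in the center of the quaternion algebra. The center acts on the cohomology class by a scalar, so at this stage $\psi$ is known only up to that scalar. We therefore construct a character $\psi'$ of a fixed \emph{totally real} quadratic extension $E/F$ with
\[ \det\Ind\psi'=\det\Ind\psi. \]
The same scalar occurs for $\psi'$. The field cut out by $\psi'$ can be computed from Brumer--Stark units, and over this field the scalar is $1$.

Section~\ref{s:prelim} contains the algebraic preliminaries and \S\ref{s:bs} treats totally real fields. Theorem~\ref{t:cover} is proved in \S\ref{s:covers}. The covers of Shimura curves are constructed in \S\ref{s:shimura}, and the proofs are completed in \S\ref{s:proof}.

\section{Algebraic preliminaries}\label{s:prelim}

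\subsection{Conventions and standard algorithms}\label{s:conv}

The letter $C$ denotes a positive constant that depends only on the fixed data and may change from line to line. Since $\ff$ divides $\N\ff$, we mostly use rational moduli $f\ge2$, and we write $\Cl_f(K)$ and $K(f)$. The field cut out by a character $\chi$ is $K_\chi$. For fixed $K$, the group $\Cl_f(K)$ and its characters can be listed in time $f^C$ by enumerating ideals.

A number field is given by the minimal polynomial of a primitive element and an approximation to that element. We use the following facts.
\begin{itemize}
\item An algebraic number of degree at most $d$ and logarithmic height at most $h$ is determined by a number of binary digits polynomial in $d$ and $h$. Its minimal polynomial can be found from these digits in polynomial time \cite{kll}.
\item Composita and Galois closures, with their Galois groups, can be computed in time polynomial in the size of the input and the degree of the output \cite{lenstra}. For a long list of generators one takes a linear combination with small integer coefficients as primitive element.
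\item The $p$-maximal order of a number field and its primes above $p$ can be computed in time polynomial in $p$ and the size of the input. The ring of integers can be computed in polynomial time if the largest squarefree divisor of the field discriminant is given \cite[\S1]{bl}.
\item (Linnik's theorem.) For fixed $K$, every class in $\Cl_f(K)$ contains a prime ideal of degree one, prime to $f$, with norm at most $f^C$ \cite{weiss,tz}.
\end{itemize}

\subsection{Recognizing a class field}

Our algorithm produces a list of candidate fields, some of which may be meaningless. The following lemma lets us test them.

\begin{lemma}\label{l:extract}
Fix a number field $K$. Given a Galois number field $M\supset K$ and a character $\chi$ of $\Cl_f(K)$, one can decide whether $K_\chi\subset M$, and if so compute $K_\chi$ and its Artin map. The time is polynomial in $f$ and the size of $M$.
\end{lemma}

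\begin{proof}
There are at most $[M:K]$ cyclic subextensions $H/K$ of $M$, and we test each one. The conductor--discriminant formula gives the discriminant $\delta$ of $K_\chi$, whose prime factors divide $f$ or the discriminant of $K$. Run the algorithm for the ring of integers of $H$ as if its discriminant were $\delta$. Reject $H$ unless the algorithm returns, within its time bound, an order of discriminant $\delta$.

If $H$ is not rejected, we obtain $\cO_H$ by making this order maximal at the primes dividing $\delta$. The discriminants of the intermediate fields of $H/K$ then give the conductor of $H/K$ by M\"obius inversion. Reject $H$ unless the conductor divides $f$. Finally, compute the Frobenius at a small prime in each class of $\Cl_f(K)$, and compare the kernel of the Artin map with $\ker\chi$.
\end{proof}

Thus it is enough to compute a field containing $K_\chi$ whose Galois closure has polynomial degree. In particular, to compute the ray class fields of $K$ we may replace $K$ by a fixed finite extension.

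\subsection{Extending characters}

We need an effective case of Chevalley's theorem on units.

\begin{lemma}\label{l:units}
Fix a totally real field $E$. For each $a\ge1$ there is a positive integer $q\le 2^{Ca}$ such that every totally positive unit of $E$ congruent to $1$ modulo $q$ is the $2^a$th power of a unit.
\end{lemma}

\begin{proof}
Let $E_1=E(i)$, let $w=\#\mu(E_1)$, and put $b=a+1+\ord_2w$. Fix a basis $\epsilon_1,\dots,\epsilon_s$ of the units of $E_1$ modulo torsion. The extension $E_1(\mu_{2^b})/E_1$ is cyclic, and its quadratic subextension is generated by the square root of a root of unity in $E_1$. Hence the $\epsilon_i$ are independent modulo squares in $E_1(\mu_{2^b})$.

Apply Linnik's theorem to the abelian extension $E_1(\mu_{2^b},\sqrt{\epsilon_1},\dots,\sqrt{\epsilon_s})$ of $E_1$. We obtain odd primes $\fs_1,\dots,\fs_s$ of degree one and norm at most $2^{Ca}$, split in $E_1(\mu_{2^b})$, such that $\epsilon_i$ is a nonsquare modulo $\fs_j$ exactly when $i=j$. The matrix of discrete logarithms of the $\epsilon_i$ at the $\fs_j$ is then invertible modulo $2^b$.

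Let $q=\prod\N\fs_j$, and let $\epsilon=\zeta\prod\epsilon_i^{n_i}$ be a unit as in the statement, with $\zeta\in\mu(E_1)$. Raising to the power $w$ gives $2^b\mid wn_i$ for all $i$. So $\epsilon=\zeta v^{2^{a+1}}$ for a unit $v$ of $E_1$. Taking norms to $E$ and using positivity, we get $\epsilon=(\N_{E_1/E}v)^{2^a}$.
\end{proof}

\begin{lemma}\label{l:extend}
Fix a quadratic extension $E/F$ of totally real fields. Every character of $\Cl_f(F)$ is the restriction to $\A_F^*$ of a character of $\Cl_{f'}(E)$, for some $f'\le f^C$.
\end{lemma}

\begin{proof}
Let $U_f(E)$ be the group of id\`eles that are units congruent to $1$ modulo $f$ and are positive at the real places. Choose $a\ge1$ with $2^a\le f^C$ such that $2^a$ kills the $2$-part of $(\cO_E/f)^*$. Let $f'=fq$, where $q$ is given by Lemma~\ref{l:units} for $a+1$. Any element of $E^*\cap U_{f'}(E)$ equals $v^2$, where $v$ is the $2^a$th power of a unit. Modulo $f$, the unit $v$ has odd order and square $1$. Hence $v\in U_f(E)$.

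Now let $z\in\A_F^*$ have trivial class in $\Cl_{f'}(E)$. Write $z=\beta u$ with $\beta\in E^*$ and $u\in U_{f'}(E)$, and let $\tau$ generate $\Gal(E/F)$. Then $\beta/\tau\beta=\tau u/u=v^2$ with $v$ as above. Since $v\cdot\tau v$ is totally positive with square $1$, we have $v^2=v/\tau v$. Therefore $\beta/v\in F^*$, and $z=(\beta/v)(vu)$ lies in $F^*U_f(F)$. So a character of $\Cl_f(F)$ factors through the image of $\A_F^*$ in $\Cl_{f'}(E)$, and it extends to that group.
\end{proof}

\section{Brumer--Stark units}\label{s:bs}

In this section we bound the cost of the explicit class field theory of totally real fields. We use the form given by Roset and Xu \cite{rx}, in which a quadratic twist makes the Gross--Stark formula sufficient. The Brumer--Stark theorem keeps the heights of the generators polynomial.

\begin{prop}\label{p:real}
For a fixed totally real field $F$, the field $F(f)$ can be computed in deterministic time $f^C$.
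\end{prop}

\begin{proof}
We may assume that $F$ is Galois over $\Q$ of degree $d\ge2$, and that $f$ is divisible by twice its discriminant. Let $\chi$ be a character of $\Cl_f(F)$.

We first choose a twist and a prime. Take a prime $\fr\nmid f$ of degree one and norm at most $f^C$. Choose $\alpha\in\cO_F$, with conjugates of size at most $f^C$, that has valuation $1$ at $\fr$ and valuation $0$ at the other conjugates of $\fr$. We also prescribe its signs so that $\psi=\chi\eta$ is totally odd, where $\eta$ is the character of $F(\sqrt\alpha)/F$. By ramification, the square roots of the conjugates of $\alpha$ are independent over $F(f)$. Linnik's theorem gives a prime $\fp$ of prime norm $p\le f^C$, with $p\nmid f\N\alpha$, such that $\fp$ splits in $F(f)$, $\eta(\fp)=1$, and $\eta(\fp')=-1$ for the other primes $\fp'\mid p$. As $F(f)$ is Galois over $\Q$, it follows that $\psi(\fp)=1$ and $\psi(\fp')=-1$.

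Let $H=F_\psi$, a CM field with cyclic Galois group $G$ over $F$. Let $S$ consist of the infinite places, the primes ramified in $H$, and the primes $\fp'$. Let $T$ consist of one prime outside $S\cup\{\fp\}$, of norm at most $f^C$ and residue characteristic greater than $d+1$. Fix $\fP\mid\fp$, so that $H\subset H_\fP=\Q_p$. The Brumer--Stark theorem \cite{dk1,dksw} provides $u\in H^*$, of absolute value $1$ at every place not above $\fp$, with
\[ \ord_\fP(\sigma u)=\zeta_{S,T}(\sigma,0)\qquad(\sigma\in G). \]
No place of $S$ splits completely in $H$, so $H=F(u^{p-1})$ by Tate's argument; see \cite[Lemma 2.3]{dk2} and \cite[Proposition 2.3]{rx}.

Fix $\sigma$ and put $a_j=\zeta_{S\cup\{\fp\},T}(\sigma,-j(p-1))$ for $j\ge0$. By Deligne and Ribet \cite{dr}, there is a $\Z_p$-valued measure $\mu$ on $1+p\Z_p$ with $a_j=\int z^j\,d\mu(z)$. The rank one Gross--Stark formula \cite{ddp,ventullo}, stated in \cite[Theorem 1.3]{rx}, says that $(p-1)\log_p(\sigma u)=\int\log_p z\,d\mu(z)$. Writing $\nabla$ for the forward difference in $j$, we obtain
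\begin{equation}\label{e:bs}
\sigma(u)^{p-1}=p^{(p-1)\zeta_{S,T}(\sigma,0)}
\exp_p\Big(\sum_{i\ge1}\frac{(-1)^{i-1}}{i}\nabla^ia_0\Big),
\qquad \nabla^ia_0\in p^i\Z_p .
\end{equation}

Shintani's formula \cite{shintani} expresses $a_j$ as a sum over a fixed set of cones and at most $f^C$ lattice points. Each term is a Taylor coefficient, of order at most $Cp(j+1)$, of an explicit function of at most $d$ variables. So $a_j$ can be computed in time polynomial in $f$ and $j$. The same formula computes $\zeta_{S,T}(\sigma,0)$ and bounds it by $f^C$. Hence \eqref{e:bs} can be evaluated to $b$ digits in time $(fb)^C$.

For some $e\le f^C$, the coefficients of $p^e\prod_\sigma(X-\sigma(u)^{p-1})$ lie in $\cO_F$, and their conjugates are bounded by $2^{\#G}p^e$. They are therefore determined by their residues modulo $\fp^b$ for some $b\le f^C$. We recover them by solving a closest vector problem in the fixed dimension $d$. This gives $H$, and $F_\chi\subset H(\sqrt\alpha)$. Lemma~\ref{l:extract} completes the proof.
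\end{proof}

\section{Marked covers}\label{s:covers}

We now prove Theorem~\ref{t:cover}. Fix $t\in k(X)$ such that $t(x)=0$ and $t\colon X\to\mathbf{P}^1$ is unramified above $0$. Let $\Y=(Y,y_1,y_2)$ have degree $n\ge2$. Let $g$ be the genus of $Y$, so $g\le Cn$.

\subsection{Jets of differentials}

Let $g_X$ be the genus of $X$ and put $N=(2g_X-2)n^2+1$. Define
\[ J\colon H^0(Y,\Omega^1)\longrightarrow\C^{2N} \]
by listing the first $N$ coefficients in the expansions $\omega=\sum a_jt^j\,dt$ at $y_1$ and at $y_2$. This map is injective because $N>2g-2$. Its image $V=V(\Y)$ is defined over $\Qbar$, and $V(\Y^\sigma)=V(\Y)^\sigma$ for $\sigma\in G_k$.

\begin{lemma}\label{l:jets}
Two marked covers of degree $n$ with the same space $V$ are isomorphic. Hence the field of definition of $V$ over $k$ is $k(\Y)$.
\end{lemma}

\begin{proof}
Ratios of holomorphic differentials generate $\C(X)$. On a hyperelliptic curve they generate a rational function field, which cannot contain $\C(X)$. So no cover of $X$ is hyperelliptic.

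Suppose that $V(\Y)=V(\Y')$. There is then an isomorphism $\iota\colon H^0(Y',\Omega^1)\to H^0(Y,\Omega^1)$ that preserves both jets. Let $Z_i$ be the component of $Y\times_XY'$ through $(y_i,y_i')$. It has degree at most $n^2$ over $X$, so a nonzero holomorphic differential on $Z_i$ has fewer than $N$ zeros. Hence $\omega$ and $\iota\omega$ have the same pullback to $Z_i$ for every $\omega$. Taking ratios gives $\C(Y)=\C(Y')$ inside $\C(Z_i)$. We obtain isomorphisms $\varphi_i\colon Y\to Y'$ over $X$ with $\varphi_i(y_i)=y_i'$ and $\varphi_i^*=\iota$. The canonical map of $Y'$ is an embedding, so $\varphi_1=\varphi_2$.
\end{proof}

\subsection{Splitting over $p$-adic discs}

The next lemma is a weak form of a theorem of Dwork and Robba \cite{dworkrobba}. We include a proof of the version that we need.

\begin{lemma}\label{l:disc}
Let $Y\to\mathbf{P}^1$ be a finite morphism of smooth curves over $\C_p$, of degree $m$, that is \'etale over the disc $|t|<r$. Then it has a section over $|t|<r|m!|^2$ through each point above $0$.
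\end{lemma}

\begin{proof}
After shrinking the disc arbitrarily little and rescaling, we may assume that the map is \'etale over the closed unit disc, and we must find sections over $|t|<|m!|^2$. Let $\cE$ be the completion of $\C_p(t)$ for the Gauss norm. For a finite extension $\cE'$ of $\cE$, the Taylor map
\[ a\longmapsto a(t+s)=\sum_j a^{(j)}s^j/j! \]
is a ring homomorphism $\cE'\to\cE'[[s]]$. Say that $\cE'$ has radius $\rho$ if all these series converge for $|s|<\rho$. In that case $a(t+s)$ is invertible on this disc for $a\ne0$, and therefore $|a(t+s)/a-1|\le|s|/\rho$.

The field $\cE$ has radius $1$. By Hensel's lemma, radius $\rho$ is inherited by unramified extensions. By the binomial series, it is inherited by Kummer extensions of degree prime to $p$, while a Kummer extension of degree $p$ has radius $\rho|p|^{p/(p-1)}\ge\rho|p|^2$. Inertia groups are solvable and $\cE$ contains all roots of unity. So a Galois extension of $\cE$ of degree $e$ has radius $|e|^2$, and any extension of degree at most $m$ has radius $|m!|^2$.

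Let $\mathcal{A}$ be the affinoid algebra of the preimage of the closed unit disc. It is stable under $d/dt$ because the map is \'etale. Its supremum norm is the maximum of the absolute values on the factors of $\mathcal{A}\otimes\cE$, which are fields of degree at most $m$ over $\cE$. Hence the Taylor series of every element of $\mathcal{A}$ at a point above $0$ converges for $|t|<|m!|^2$. These series define the section.
\end{proof}

\subsection{The height bound}

Give $H^0(Y,\Omega^1)$ the norm $\|\omega\|^2=i\int\omega\wedge\overline\omega$, and give $\C^{2N}$ the standard Hermitian norm. Let $P$ be the matrix of the orthogonal projection onto $V$.

\begin{prop}\label{p:height}
The entries of $P$ lie in $k(\Y)\cdot\overline{k(\Y)}$ and have logarithmic height at most $n^C$. Moreover, if $D\ge[k(\Y):\Q]$, then
\begin{equation}\label{e:lower}
|J\omega|\ge\exp(-Dn^C)\,\|\omega\|\qquad\text{for all }\omega\in H^0(Y,\Omega^1).
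\end{equation}
\end{prop}

\begin{proof}
We use Bost's slope method. Choose a number field $k_1$ that contains the branch points of $t$, and over which $\Y$ is defined and $Y$ has a semistable model. The sections of the relative dualizing sheaf form a lattice in $H^0(Y_{k_1},\Omega^1)$. This lattice defines a norm at each finite place $w$, and we use the $L^2$ norm at each infinite place. On $k_1^{2N}$ we use the maximum norm at finite places and the Hermitian norm at infinite places. Sums over $w$ are weighted by $[k_{1,w}:\Q_w]/[k_1:\Q]$.

Let $r_w$ be the minimum of $1$ and the absolute values of the finite branch points of $t$. Put $m=n\deg t$. Set $\rho_w=r_w|m!|_w^2$ for finite $w$ and $\rho_w=r_w$ for infinite $w$. Then
\[ \sum_w\log(1/\rho_w)\le C+2\log m!. \]
At every place, $t$ identifies a neighborhood of $y_i$ with the disc $|t|<\rho_w$. For finite $w$ this is Lemma~\ref{l:disc}.

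Let $\omega=\sum a_jt^jdt$ have norm at most $1$ at $w$. If $w$ is infinite, integration over the disc gives $2\pi\sum|a_j|^2\rho_w^{2j+2}/(j+1)\le1$. Suppose that $w$ is finite, and let $0<|c|<\rho_w$. Since $g\ge2$, the disc $|t|<|c|$ is the residue class of a smooth point on some semistable model over $\cO_{\C_p}$ \cite{bpr}. All semistable models have the same global sections of the dualizing sheaf. So $\omega$ lies in $\cO_{\C_p}[[t/c]]\,d(t/c)$, and letting $|c|\to\rho_w$ gives $|a_j|\le\rho_w^{-j-1}$.

Thus $\|J\|_w\le b_w$, where $b_w=\rho_w^{-N}$ for finite $w$ and $b_w=\sqrt N\rho_w^{-N}$ for infinite $w$. We have $b_w\ge1$ and $\sum_wg\log b_w\le n^C$. Let $h(V)\ge0$ be the height of the Pl\"ucker vector of $V$, and let $h_F$ be the stable Faltings height of the Jacobian of $Y$. By their definitions,
\[ \sum_w\log\|\wedge^gJ\|_w=h(V)+h_F. \]
Bost's inequality states that $h_F\ge-C_0g$ for an absolute constant $C_0$; a proof is in the appendix of \cite{gr}. Therefore
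\begin{equation}\label{e:slope}
h(V)+\sum_w\big(g\log b_w-\log\|\wedge^gJ\|_w\big)\le n^C,
\end{equation}
and every term on the left is nonnegative.

In particular $h(V)\le n^C$. Let $\Phi$ be the matrix whose columns are the reduced echelon basis of $V$. Its entries lie in $k(\Y)$, and up to sign they are Pl\"ucker coordinates divided by one fixed Pl\"ucker coordinate. The formula $P=\Phi(\Phi^*\Phi)^{-1}\Phi^*$ and Cramer's rule give the first assertion.

At an infinite place, $\|\wedge^gJ\|_w$ depends only on the induced embedding of $k(\Y)$. The places inducing the given embedding have total weight at least $1/D$. So \eqref{e:slope} gives $\|\wedge^gJ\|\ge b_w^g\exp(-Dn^C)$ at the given embedding. All singular values of $J$ are at most $b_w$, and \eqref{e:lower} follows.
\end{proof}

\subsection{Approximation of the projector}

\begin{prop}\label{p:approx}
Given $\Y$ and $D\ge[k(\Y):\Q]$, the matrix $P$ can be computed to $b$ binary digits in time polynomial in $nDb$.
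\end{prop}

\begin{proof}
We begin with data that depend only on $X$. Choose finitely many $t_\alpha\in\Qbar(X)$, each identifying an open subset of $X(\C)$ with the disc $|t_\alpha|<4$. Let $X_\alpha(r)$ be the part of this subset where $|t_\alpha|<r$. We require that the $X_\alpha(1)$ cover $X(\C)$, and that one chart is centered at $x$ with coordinate an integer multiple of $t$. For $\alpha\ne\beta$, cover the intersection of the closures of $X_\alpha(1)$ and $X_\beta(1)$ by finitely many \emph{small discs} $|s|<1$. Here $s$ is an affine function of $t_\alpha$ with coefficients in $\Q(i)$, and the disc $|s|\le2$ lies in $X_\alpha(2)\cap X_\beta(2)$.

Each chart has $n$ lifts to $Y$, which we call sheets. Each lift of a small disc lies in one $\alpha$-sheet and one $\beta$-sheet. These incidences are read off from the permutation action of finitely many fixed elements of $\pi_1(X(\C),x)$.

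Let $R\ge N$ and $\varepsilon=(2/3)^R$. Let $E_R$ be the space of families $f=(f_i)$, indexed by the sheets, in which $f_i$ is a polynomial in $t_\alpha$ of degree less than $R$ multiplied by $dt_\alpha$. Let $|f|$ be the Hermitian norm of the vector of coefficients. Taking jets at $y_1$ and $y_2$ defines $J_R\colon E_R\to\C^{2N}$.

On each lift of a small disc, write $h(s)\,ds$ for the difference of the two forms $f_i$. Let $\delta f$ be the vector of the first $4R$ Taylor coefficients of all the functions $h$. Since $|h|\le C2^R|f|$ for $|s|\le2$, the omitted coefficients of each $h$ have norm at most $C8^{-R}|f|$. We claim the following.
\begin{itemize}
\item[(a)] If $\|\omega\|\le1$, there is $f\in E_R$ with $J_Rf=J\omega$, $|f|\le Cn$ and $|\delta f|\le Cn\varepsilon$.
\item[(b)] If $|f|\le1$ and $|\delta f|\le\varepsilon$, then $J_Rf$ is within $C^N\varepsilon$ of $V$.
\end{itemize}

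For (a), truncate the Taylor series of $\omega$ on each sheet. The $j$th coefficient is at most $C3^{-j}$, so the error for $|t_\alpha|\le2$ is at most $C\varepsilon$.

For (b), pull back a fixed partition of unity subordinate to the $X_\alpha(1)$, obtaining one function $\phi_i$ for each sheet. Put $\eta=\sum\phi_if_i$. On the part of the $i$th sheet above $X_\alpha(1)$ we have
\[ \eta-f_i=\sum_j\phi_j(f_j-f_i),\qquad
\overline\partial\eta=\sum_j\overline\partial\phi_j\wedge(f_j-f_i). \]
Both forms have $L^2$ norm at most $C\varepsilon$ there, for the hyperbolic metric. The surface $Y$ has area at most $Cn$ and injectivity radius at least that of $X$. So its Cheeger constant is at least $1/(Cn)$, and the first positive eigenvalue of its Laplacian is at least $1/(Cn^2)$. In the Hodge decomposition $\eta=\omega+\partial u$, with $\omega$ holomorphic, we therefore have
\[ \|\partial u\|\le Cn\|\overline\partial\eta\|\le Cn^2\varepsilon. \]
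Thus $f_i-\omega$ has norm at most $Cn^2\varepsilon$ on the unit discs around $y_1$ and $y_2$. Cauchy's estimates give (b).

Now form the Hermitian matrices
\[ Q=1+\varepsilon^{-2}\delta^*\delta,\qquad A=J_RQ^{-1}J_R^*. \]
For $v\in\C^{2N}$, the number $v^*Av$ is the maximum of $|v^*J_Rf|^2$ subject to $f^*Qf\le1$. Let $L=\exp(Dn^C)$ with $C$ large. Statement (b) gives the first inequality below. The second follows from \eqref{e:lower} and from (a), applied to a multiple of the differential whose jet is $Pv$:
\begin{equation}\label{e:two}
v^*Av\le L\varepsilon^2|v|^2\quad(v\perp V),\qquad |Pv|^2\le L\,v^*Av\quad(v\in\C^{2N}).
\end{equation}
Put $S=\varepsilon(A+\varepsilon)^{-1}$. As Hermitian matrices, $SAS\le\varepsilon/4$ and $(1-S)^2\le A/(4\varepsilon)$. By \eqref{e:two}, both $PS$ and $(1-S)(1-P)$ have norm at most $\frac12\sqrt{L\varepsilon}$. Since $(1-S)-P=(1-S)(1-P)-SP$, we conclude that
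\[ \|A(A+\varepsilon)^{-1}-P\|\le\sqrt{L\varepsilon}. \]

It suffices to take $R$ polynomial in $nDb$. The entries of $\delta$ are Taylor coefficients of products of fixed algebraic functions. They lie in a fixed number field and can be computed in time polynomial in $R$. So $A(A+\varepsilon)^{-1}$ can be computed exactly in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cover}]
By Proposition~\ref{p:height}, the entries of $P$ have degree at most $D^2$ and height at most $n^C$. By Proposition~\ref{p:approx} and \S\ref{s:conv}, we can compute them exactly, together with the field $k'$ that they generate over $k$. The columns of $P$ span $V$, so $k'\supset k(\Y)$ by Lemma~\ref{l:jets}.
\end{proof}

\section{Shimura curves and Hilbert modular forms}\label{s:shimura}

In this section $F$ is a totally real field of even degree and $K/F$ is quadratic. Fix a prime $\fq$ of $F$ that is inert in $K$. Fix also a totally real quadratic extension $E/F$ in which $\fq$ is inert.

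\subsection{The tower of curves}\label{s:tower}

Let $B$ be the quaternion algebra over $F$ ramified exactly at $\fq$ and at the real places other than the given embedding $F\subset\R$. Let $\cO_B$ be a maximal order, and let $U(m)$ be the group of elements of $\widehat\cO_B^*$ congruent to $1$ modulo the integer $m$. The Shimura curve $X(m)$ is a smooth projective curve over $F$ with
\[ X(m)(\C)=B^*\backslash(\C-\R)\times\widehat B^*/U(m). \]
The right action of $\widehat B^*$ on this tower is defined over $F$, and $G_F$ permutes the geometric components of $X(m)$ transitively \cite{carayol1}.

Fix $m_0$ divisible by $3\N\fq$. Suppose that $\gamma\in B^*$ lies in a conjugate of $U(m_0)$ and has a fixed point in $\C-\R$. Then $\gamma/\overline\gamma$ is a root of unity congruent to $1$ modulo $3$, so $\gamma$ is central. Hence for $m_0\mid m$ the map $X(m)\to X(m_0)$ is \'etale and Galois, with group
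\[ \Delta(m)=U(m_0)/U(m)Z,\qquad Z=F^*\cap U(m_0). \]
This group has order at most $m^C$.

Let $\Gamma$ be the group of elements of $B^*\cap U(m_0)$ with totally positive reduced norm. Let $X$ be the component of $X(m_0)_{\Qbar}$ uniformized by $\Gamma/Z$. We may assume that $X$ has genus at least $3$ and is not hyperelliptic. Indeed, a group acting freely on a hyperelliptic curve embeds in $\mathrm{PGL}_2(\C)$. Each of its nontrivial elements agrees with the hyperelliptic involution at some point, and so has order $2$. Such a group has order at most $4$, and it suffices to enlarge $m_0$.

Fix an algebraic point $x=[z_0,1]$ of $X$ and a number field $k\supset F$ over which $X$ and $x$ are defined. The fiber of $X(m)$ above $x$ consists of the points $[z_0,u]$ with $u\in\Delta(m)$, and $\pi_1(X(\C),x)=\Gamma/Z$ acts on it by left translation.

\begin{lemma}\label{l:central}
There are $\gamma_1,\gamma_2\in\Gamma$ and an integer $m_1\ge1$ with the following property. If $m_0\mid m$ and $u\in U(m_0)$ commutes with $\gamma_1$ and $\gamma_2$ in $\Delta(m_1m)$, then $u\in\widehat\cO_F^*\,U(m)$.
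\end{lemma}

\begin{proof}
Choose $\gamma_1,\gamma_2$ whose squares do not commute. The common centralizer of these squares in $B$ is $F$, so the map
\[ \cO_B/\cO_F\longrightarrow\cO_B^2,\qquad b\longmapsto(b\gamma_1^2-\gamma_1^2b,\ b\gamma_2^2-\gamma_2^2b) \]
is injective. Let $m_1$ kill the torsion of its cokernel. By hypothesis $u\gamma_iu^{-1}\equiv z_i\gamma_i$ modulo $m_1m$, with $z_i\in Z$. Taking reduced norms gives $z_i^2\equiv1$, so $u$ commutes with $\gamma_i^2$ modulo $m_1m$. By the choice of $m_1$, the element $u$ is congruent modulo $m$ to an element of $\widehat\cO_F$.
\end{proof}

\subsection{The Hecke algebra}

Let $m_0\mid m$ and $\Lambda=H^1(X(m)(\C),\Z)$. Let $\T\subset\End(\Lambda\otimes\Q)$ be the $\Q$-algebra generated by the Hecke operators $T_\fp$ and $S_\fp$ for $\fp\nmid m$. It is a product of number fields, and the center $\widehat F^*$ acts through $\T$.

\begin{lemma}\label{l:hecke}
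The lattice $\Lambda$, given by cocycles, and the algebra $\T$ can be computed in time $m^C$.
\end{lemma}

\begin{proof}
We bound the cost of the method of Greenberg and Voight \cite{gv,voight}. Fix representatives $g_j\in\widehat B^*$ for the components of $X(m_0)(\C)$, and presentations of their fundamental groups $\Gamma_j/Z$. Then $\Lambda=\bigoplus_jH^1(\Gamma_j/Z,\Z[\Delta(m)])$, which is computed by linear algebra.

To compute $T_\fp$, one writes $g_j\varpi=\beta g_{j'}u$ for each of the $\N\fp+1$ coset representatives $\varpi$. Here $u\in U(m_0)$, and $\beta\in B^*$ has totally positive reduced norm. The element $\beta$ lies in a fixed lattice, and its norm to $\Q$ is at most $(\N\fp)^C$. We may multiply it on the right by any element of $\Gamma_{j'}$. Since $Z$ has finite index in $\cO_F^*$ and $\Gamma_{j'}/Z$ is cocompact, $\beta$ can be taken of size at most $(\N\fp)^C$. So it is found by enumeration.

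The formula for $T_\fp$ on cocycles involves elements $\beta^{-1}\gamma\beta'\in\Gamma_{j'}$, where $\gamma$ is one of the fixed generators. These also have size at most $(\N\fp)^C$. By cocompactness they are, modulo $Z$, words of length at most $C\log\N\fp$, and the words are again found by enumeration. Thus $T_\fp$, and likewise $S_\fp$, can be computed in time $(m\N\fp)^C$.

The eigensystems of $\T$ come from Hilbert cusp forms of parallel weight $2$ and conductor of norm at most $m^C$. Brumley's effective multiplicity one theorem \cite{brumley} says that two distinct cuspidal representations differ at a prime, unramified for both, whose norm is polynomial in their analytic conductors. We apply it after twisting by a Dirichlet character of conductor at most $m^C$ that is highly ramified at all primes dividing $m$. It follows that the operators with $\N\fp\le m^C$ separate the eigensystems, so they generate $\T$.
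\end{proof}

\subsection{Galois representations}

Let $\ell$ be a prime. Each eigenspace of $\T$ in $\Lambda\otimes\Qbar_\ell=H^1(X(m)_{\Qbar},\Qbar_\ell)$ is a sum of copies of a two-dimensional representation of $G_F$ \cite{carayol2}. Up to duality and a cyclotomic twist, this is the representation attached to the corresponding Hilbert modular form. These normalizations play no role below, and we write $\approx$ for isomorphism up to duality and cyclotomic twist.

A prime $\lambda\mid\ell$ of the maximal order of $\T$ thus has a residual representation $\rhobar_\lambda$. The action of the center, reduced modulo $\lambda$, gives a character $c_\lambda$ of $\widehat F^*$. We call $\lambda$ \emph{good} if $\rhobar_\lambda$ is absolutely irreducible and both $\rhobar_\lambda$ and $c_\lambda$ are defined over $\F_\ell$.

\begin{lemma}\label{l:W}
Given $\lambda$, one can compute in time $(m\ell)^C$ a nonzero $G_F$-stable subspace $W_\lambda\subset H^1(X(m)_{\Qbar},\F_\ell)$. If $\lambda$ is good, then $W_\lambda$ is a direct sum of copies of $\rhobar_\lambda$, and the center acts on it by $c_\lambda$.
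\end{lemma}

\begin{proof}
Localize $\Lambda$ at $\ell$. Let $\cO$ be the integral closure of $\Z_{(\ell)}$ in $\T$, and let $\Lambda'=\cO\Lambda$. These can be computed in time $(m\ell)^C$. In particular there is $e\le(m\ell)^C$ with $(\prod_{\mu\mid\ell}\mu)^e\Lambda'\subset\ell\Lambda$. Put $\fb=\prod_{\mu\ne\lambda}\mu^e$, and let $W_j$ be the image of $\Lambda\cap\lambda^j\fb\Lambda'$ in $\Lambda/\ell\Lambda$.

We have $W_e=0$. After $\ell$-adic completion, $\fb\Lambda'$ contains the direct summand $\Lambda'_\lambda$, which meets the completion of $\Lambda$ in a nonzero saturated sublattice. So $W_0\ne0$. Let $W_\lambda$ be the last nonzero $W_j$. As a module over $G_F\times\widehat F^*$, it is a subquotient of
\[ \lambda^j\fb\Lambda'/\lambda^{j+1}\fb\Lambda'\cong\Lambda'/\lambda\Lambda'. \]

Suppose that $\lambda$ is good. The image $\mathcal{R}$ of $\cO_\lambda[G_F]$ in $\End(\Lambda'_\lambda)$ is free of rank at most $4$ over $\cO_\lambda$. After extension of scalars, $\rhobar_\lambda$ maps $\mathcal{R}/\lambda\mathcal{R}$ onto $M_2(\overline\F_\ell)$, and hence isomorphically. So every $\mathcal{R}/\lambda\mathcal{R}$-module is a sum of copies of $\rhobar_\lambda$. This applies to $\Lambda'/\lambda\Lambda'$, and the conclusion passes to $\F_\ell[G_F]$-subquotients.
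\end{proof}

\subsection{Construction of two eigenforms}

Finitely many local characters of finite order, at distinct places, are the components of a global character of finite order. So we can fix a finite set $\Psi$ of finite order characters of $K$ with the following property. For every ray class character $\chi$ of $K$ there is $\psi_0\in\Psi$ such that $\Ind_K^F(\chi\psi_0)$ is totally odd and is irreducible on the decomposition group at $\fq$. Indeed, it suffices to realize each pattern of signs together with each of two components at $\fq$, one trivial and one not invariant under $\Gal(K/F)$.

\begin{prop}\label{p:forms}
Let $\chi$ be a character of $\Cl_f(K)$, and let $\psi=\chi\psi_0$ be as above. There are a prime $\ell$, a multiple $m$ of $m_0$ and an integer $f'$, all at most $f^C$, a character $\psi'$ of $\Cl_{f'}(E)$, and good primes $\lambda,\lambda'\mid\ell$ of level $m$, such that
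\[ \rhobar_\lambda\approx\Ind_K^F\overline\psi,\qquad
\rhobar_{\lambda'}\approx\Ind_E^F\overline{\psi'},\qquad c_\lambda=c_{\lambda'}. \]
Here the reductions $\overline\psi$ and $\overline{\psi'}$ take values in $\F_\ell^*$ and have the same kernels as $\psi$ and $\psi'$.
\end{prop}

\begin{proof}
Let $\eta_K$ and $\eta_E$ be the quadratic characters of $F$ attached to $K$ and $E$. Lemma~\ref{l:extend} gives a character $\psi'$ with
\[ \psi'|_{\A_F^*}=\eta_E\eta_K\,\psi|_{\A_F^*}. \]
This means that $\Ind\psi$ and $\Ind\psi'$ have the same determinant, so both are totally odd. Let $\tau$ generate $\Gal(E/F)$, and fix a finite order character $\theta$ of $E$ such that $(\theta/\theta^\tau)^2$ is nontrivial at $\fq$. Multiplying $\psi'$ by $\theta/\theta^\tau$ does not change its restriction to $\A_F^*$. After doing so if necessary, $\Ind\psi'$ is also irreducible at $\fq$.

By Linnik's theorem there is a prime $\ell\le f^C$ congruent to $1$ modulo $2m_0$ and modulo the orders of $\psi$ and $\psi'$. Reduction modulo a prime above $\ell$ is injective on the values of these characters. The two reduced representations therefore remain absolutely irreducible at $\fq$.

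By \cite[\S12]{jl}, the two induced representations correspond to Hilbert cusp forms of parallel weight one with the same nebentypus. Their levels divide a multiple $m'\le f^C$ of $m_0$. There is a form of level one, trivial nebentypus and positive parallel weight divisible by $\ell-1$ whose $q$-expansions are congruent to $1$ modulo $\ell$; see \cite[Lemma 1.4.2]{wiles} and \cite[\S5.2]{dk2}. Multiply both cusp forms by it, and apply the Deligne--Serre lemma \cite[Lemme 6.11]{ds}. We obtain cuspidal eigenforms of level $m'$, of one weight $\kappa\ge2$ and one nebentypus, with the two given residual representations.

These eigenforms are supercuspidal at $\fq$, by local--global compatibility \cite{carayol2,taylor}. They transfer to $B^*$ by the Jacquet--Langlands correspondence, and the transfers have vectors fixed by $U(m')$. So their eigensystems occur in $H^1(X(m')(\C),\mathcal{L})$, where $\mathcal{L}$ is the integral $\ell$-adic local system attached to $\bigotimes\Sym^{\kappa-2}$, the product being over the embeddings of $F$. The group $Z$ acts trivially on this representation, since its elements have norm $1$.

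We now pass to weight two, as in \cite[\S2]{bdj}. Let $m=\ell m'$. The reduction of $\mathcal{L}$ is constant on $X(m)$. The eigensystems in $H^0(X(m)(\C),\overline\F_\ell)$ belong to reducible representations. Hence the inflation--restriction sequence shows that our two residual eigensystems occur in $H^1(X(m)(\C),\overline\F_\ell)=\Lambda\otimes\overline\F_\ell$. They lift to eigensystems of $\T$, which define $\lambda$ and $\lambda'$. The two eigenforms of weight $\kappa$ have the same $S_\fp$-eigenvalues, and these reduce into $\F_\ell$. So $c_\lambda=c_{\lambda'}$, and both primes are good.
\end{proof}

\subsection{The four covers}

\begin{prop}\label{p:four}
Let $\lambda,\lambda'\mid\ell$ be good primes of level $m$ with $c_\lambda=c_{\lambda'}$. One can compute in time $(m\ell)^C$ a Galois number field $M_0\supset k$ such that the trivial character is a constituent of the restriction of $\rhobar_\lambda$ to $G_{M_0}\cap\ker\rhobar_{\lambda'}$.
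\end{prop}

\begin{proof}
Write $y$ and $\tilde y$ for the point $[z_0,1]$ on $X(m)$ and on $X(m_1m)$, respectively. Let $Y$ and $\tilde Y$ be the geometric components containing them. With $\gamma_1,\gamma_2$ as in Lemma~\ref{l:central}, the first two marked covers of $X$ are
\[ (\tilde Y,\tilde y,\tilde y\gamma_1),\qquad(\tilde Y,\tilde y,\tilde y\gamma_2). \]
Since $G_F$ is transitive on components, some $\xi\in W_\lambda$ has nonzero restriction to $Y$. This restriction defines a connected $\F_\ell$-torsor $Y_\xi\to Y$. We mark a point above $y$ and its translate by $1\in\F_\ell$. This is the third cover. The fourth is defined in the same way from a class $\xi'\in W_{\lambda'}$. All four have degree at most $(m\ell)^C$, and their permutation actions are given by \S\ref{s:tower} and by the cocycles $\xi$ and $\xi'$.

For $\sigma\in G_k$ write $\sigma\tilde y=\tilde yu_\sigma$. The map $\sigma\mapsto u_\sigma$ is a homomorphism to $\Delta(m_1m)$. The intersection of its kernel with the kernels of $\rhobar_\lambda$ and $\rhobar_{\lambda'}$ is a normal subgroup of $G_k$ of index at most $\ell^8\,\#\Delta(m_1m)$. By Lemma~\ref{l:W} this subgroup fixes all four covers. Since $k$ is fixed, their fields of moduli lie in a Galois number field of degree at most $(m\ell)^C$. By Theorem~\ref{t:cover} we can compute a Galois number field $M_0$ containing all four.

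Let $\sigma\in G_{M_0}$. The conjugate by $\sigma$ of $(\tilde Y,\tilde y,\tilde y\gamma_i)$ has marked points $\tilde yu_\sigma$ and $\tilde yu_\sigma\gamma_i$. Translation by $u_\sigma^{-1}$ identifies it with
\[ (\tilde Y,\ \tilde y,\ \tilde yu_\sigma\gamma_iu_\sigma^{-1}). \]
This is isomorphic to the original cover, and an automorphism of $\tilde Y$ over $X$ that fixes $\tilde y$ is the identity. So $u_\sigma$ commutes with $\gamma_1$ and $\gamma_2$. By Lemma~\ref{l:central}, we have $\sigma y=yz$ for some $z\in\widehat\cO_F^*$.

Let $\tilde\sigma$ be the composite of $\sigma$ with translation by $z^{-1}$ on $X(m)_{\Qbar}$. It fixes $y$, so it preserves $Y$. Since $c_\lambda=c_{\lambda'}$, there is a single scalar $c\in\F_\ell^*$ such that $\tilde\sigma=c\sigma$ on both $W_\lambda$ and $W_{\lambda'}$.

The conjugate of the third cover is the marked cover attached to $\tilde\sigma(\xi|_Y)$. An isomorphism between it and the third cover commutes with the projections to $Y$, because it respects the first marked point. It commutes with the action of $\F_\ell$, because it also respects the second. The same holds for the fourth cover. Hence
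\begin{equation}\label{e:fixed}
\tilde\sigma(\xi|_Y)=\xi|_Y,\qquad\tilde\sigma(\xi'|_Y)=\xi'|_Y.
\end{equation}

Suppose in addition that $\rhobar_{\lambda'}(\sigma)=1$. Then $\tilde\sigma\xi'=c\xi'$, and the second equation in \eqref{e:fixed} gives $c=1$. So $\sigma=\tilde\sigma$ on $W_\lambda$. It follows that $\sigma$ preserves the kernel of the restriction map $W_\lambda\to H^1(Y,\F_\ell)$. By the first equation, it fixes the nonzero image of $\xi$ in the quotient. This holds for every $\sigma\in G_{M_0}\cap\ker\rhobar_{\lambda'}$, and $W_\lambda$ is a sum of copies of $\rhobar_\lambda$. The proposition follows.
\end{proof}

\section{Construction of the class fields}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $K/F$ be quadratic with $F$ totally real. Composing both fields with a real quadratic field not contained in $K$, we may assume that $[F:\Q]$ is even. Let $\chi$ be a character of $\Cl_f(K)$.

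Suppose first that we are given data $(\ell,m,f',\lambda,\lambda')$ as in Proposition~\ref{p:forms}. Compute $M_0$ by Proposition~\ref{p:four} and $E(f')$ by Proposition~\ref{p:real}. Let $M$ be the Galois closure of the compositum of
\[ M_0,\qquad E(f'),\qquad \Q(\mu_\ell),\qquad K_{\psi_0}\quad(\psi_0\in\Psi). \]
It has degree at most $f^C$ and is computed in time $f^C$. The group $G_M$ lies in $G_{M_0}\cap\ker\rhobar_{\lambda'}$. Up to duality, the restriction of $\rhobar_\lambda$ to $G_M$ is the sum of $\overline\psi$ and its conjugate under $\Gal(K/F)$. By Proposition~\ref{p:four} one of these characters is trivial on $G_M$. Since $G_M$ is normal in $G_F$, both are. Hence $\psi$ is trivial on $G_M$, and so is $\chi=\psi\psi_0^{-1}$. Thus $K_\chi\subset M$.

The algorithm does not need to identify these data. There are at most $f^C$ tuples $(\ell,m,f',\lambda,\lambda')$ within the bounds of Proposition~\ref{p:forms}. We run the procedure above on each of them, and abandon any run that fails or exceeds the time bound valid for a correct tuple. We apply Lemma~\ref{l:extract} to each field obtained. The lemma accepts only correct answers, and at least one tuple succeeds. This computes $K_\chi$ and its Artin map.

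Finally, given $\ff$, take $f=2\N\ff$. The field $K(\ff)$ is the compositum of the fields $K_\chi$ for the characters $\chi$ of $\Cl_\ff(K)$, and it has degree at most $C\N\ff$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quartic}]
Let $L$ be the Galois closure of $K$, and let $F$ be the subfield fixed by all complex conjugations. Then $F$ is totally real and $\Gal(L/F)\cong(\Z/2\Z)^r$. Let $K_i$ run over the $2^r-1$ quadratic extensions of $F$ in $L$. In $\Z[\Gal(L/F)]$ we have
\[ 2^{r-1}=\sum_i\N_{L/K_i}-(2^{r-1}-1)\,\N_{L/F}. \]
Let $\chi$ be a character of $\Cl_f(K)$ and put $\chi_L=\chi\circ\N_{L/K}$. The restrictions of $\chi_L$ to $\A_{K_i}^*$ and to $\A_F^*$ are ray class characters modulo $f$. By the identity, $\chi_L^{2^{r-1}}$ is a product of powers of these characters composed with norms. So the field cut out by $\chi^{2^{r-1}}$ lies in the compositum of the fields $K_i(f)$. This compositum is computed by Theorem~\ref{t:main}, and we apply Lemma~\ref{l:extract}. As $\chi$ runs over the characters of $\Cl_\ff(K)$, the characters $\chi^{2^{r-1}}$ cut out the required subfield.

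If $K$ is a totally complex quartic field, each complex conjugation permutes the four embeddings of $K$ as a product of two disjoint transpositions. Such permutations commute and generate a group of order at most $4$. Hence $r\le2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{asuncion} J. Asuncion, \emph{Computing the Hilbert class fields of quartic CM fields using complex multiplication}, arXiv:2104.13639.

\bibitem{bpr} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. 605 (2013).

\bibitem{bruin} P. Bruin, \emph{Modular curves, Arakelov theory, algorithmic applications}, thesis, Leiden, 2010.

\bibitem{brumley} F. Brumley, \emph{Effective multiplicity one on $\mathrm{GL}_n$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. 128 (2006).

\bibitem{bl} J. A. Buchmann and H. W. Lenstra, Jr., \emph{Approximating rings of integers in number fields}, J. Th\'eor. Nombres Bordeaux 6 (1994), 221--260.

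\bibitem{bdj} K. Buzzard, F. Diamond and F. Jarvis, \emph{On Serre's conjecture for mod $\ell$ Galois representations over totally real fields}, Duke Math. J. 155 (2010).

\bibitem{carayol1} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

\bibitem{carayol2} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem{cs} H. Cohen and P. Stevenhagen, \emph{Computational class field theory}, in Algorithmic Number Theory, MSRI Publ. 44, 2008.

\bibitem{ddp} S. Dasgupta, H. Darmon and R. Pollack, \emph{Hilbert modular forms and the Gross--Stark conjecture}, Ann. of Math. 174 (2011).

\bibitem{dk1} S. Dasgupta and M. Kakde, \emph{On the Brumer--Stark conjecture}, Ann. of Math. 197 (2023).

\bibitem{dk2} S. Dasgupta and M. Kakde, \emph{Brumer--Stark units and explicit class field theory}, Duke Math. J. 173 (2024).

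\bibitem{dksw} S. Dasgupta, M. Kakde, J. Silliman and J. Wang, \emph{The Brumer--Stark conjecture over $\Z$}, arXiv:2310.16399.

\bibitem{dr} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).

\bibitem{ds} P. Deligne and J.-P. Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'Ec. Norm. Sup\'er. 7 (1974).

\bibitem{dworkrobba} B. Dwork and P. Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. 256 (1979).

\bibitem{ec} B. Edixhoven and J.-M. Couveignes (eds.), \emph{Computational aspects of modular forms and Galois representations}, Ann. of Math. Stud. 176, 2011.

\bibitem{fieker} C. Fieker, \emph{Computing class fields via the Artin map}, Math. Comp. 70 (2001).

\bibitem{gr} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014).

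\bibitem{gv} M. Greenberg and J. Voight, \emph{Computing systems of Hecke eigenvalues associated to Hilbert modular forms}, Math. Comp. 80 (2011).

\bibitem{jl} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, 1970.

\bibitem{jav} A. Javanpeykar, \emph{Polynomial bounds for Arakelov invariants of Belyi curves}, Algebra Number Theory 8 (2014).

\bibitem{kll} R. Kannan, A. K. Lenstra and L. Lov\'asz, \emph{Polynomial factorization and nonrandomness of bits of algebraic and some transcendental numbers}, Math. Comp. 50 (1988).

\bibitem{kmssv} M. Klug, M. Musty, S. Schiavone, J. Sijsling and J. Voight, \emph{Numerical calculation of three-point branched covers of the projective line}, LMS J. Comput. Math. 17 (2014).

\bibitem{lenstra} H. W. Lenstra, Jr., \emph{Algorithms in algebraic number theory}, Bull. Amer. Math. Soc. 26 (1992).

\bibitem{rw} D. Radchenko and C. Wheeler, \emph{Real quadratic fields and finite quantum dilogarithms I}, arXiv:2609.21892.

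\bibitem{roblot} X.-F. Roblot, \emph{Stark's conjectures and Hilbert's twelfth problem}, Experiment. Math. 9 (2000).

\bibitem{rx} M. Roset and P. Xu, \emph{Explicit class field theory for totally real fields via $p$-adic $\zeta$-functions}, arXiv:2612.00415.

\bibitem{shimura} G. Shimura, \emph{Class fields over real quadratic fields and Hecke operators}, Ann. of Math. 95 (1972).

\bibitem{shintani} T. Shintani, \emph{On evaluation of zeta functions of totally real algebraic number fields at non-positive integers}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 23 (1976).

\bibitem{taylor} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

\bibitem{tz} J. Thorner and A. Zaman, \emph{An explicit bound for the least prime ideal in the Chebotarev density theorem}, Algebra Number Theory 11 (2017).

\bibitem{ventullo} K. Ventullo, \emph{On the rank one abelian Gross--Stark conjecture}, Comment. Math. Helv. 90 (2015).

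\bibitem{voight} J. Voight, \emph{Computing automorphic forms on Shimura curves over fields with arbitrary class number}, ANTS IX, Lecture Notes in Comput. Sci. 6197, 2010.

\bibitem{weiss} A. Weiss, \emph{The least prime ideal}, J. Reine Angew. Math. 338 (1983).

\bibitem{wiles} A. Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. 94 (1988).

\end{thebibliography}

\end{document}
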